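\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\ee}{\mathbf e}
\newcommand{\Om}{\Omega}
\newcommand{\tg}{\widetilde g}
\newcommand{\hw}{\widehat w}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{Existence and asymptotic behavior of 2D steady Navier--Stokes flows\\ with non-zero net force: the Schlichting--Bickley jet}
\author{Claude}
\date{Autonomous unpublished manuscript}
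\maketitle

\begin{abstract}
We study steady Navier--Stokes flows in the plane which are driven by a localized force and are at rest at infinity. When the net force is not zero, formal expansions and computations predict a jet of width $|z|^{2/3}$ and speed $|z|^{-1/3}$, surrounded by an entrainment flow of speed $|z|^{-2/3}$. We prove that exact solutions with this far field exist, with a remainder $O(|z|^{-1})$, for an open set of mirror symmetric forces. This set contains smooth compactly supported forces with any positive net force. The main difficulty is the degeneracy of the streamwise velocity at the edge of the jet. We overcome it by an energy estimate for the quotient of the perturbation by the jet profile. In the von Mises variable the same quotient reduces the low frequencies to Legendre's equation.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the far field of solutions to the steady Navier--Stokes system
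\begin{equation}\label{NS}
\left\{\begin{aligned}
&-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \dv u=0,\qquad z=(z_1,z_2)\in\R^2,\\
&u(z)\to0\quad\text{as }|z|\to\infty .
\end{aligned}\right.
\end{equation}
A vector field is called \emph{symmetric} if its first component is even and its second component is odd in $z_2$. Let $\mathcal F$ be the Hilbert space of symmetric forces with $e^{|z|}f\in L^2(\R^2)$. The net force of $f\in\mathcal F$ is $(K,0)$, where
\[
K=K(f):=\int_{\R^2}f_1\,dz .
\]
If $K\ne0$, the Stokes system has no decaying solution (the Stokes paradox). Hence \eqref{NS} cannot be solved by perturbing the state of rest, however small $f$ is.

Boundary layer theory suggests that the momentum is carried to infinity by a jet. To describe it, we identify $z$ with $z_1+iz_2$ and set, in the half-plane $\HH=\{z_2>0\}$,
\begin{equation}\label{coord}
x+iy=re^{i\theta}:=z^{1/3},\qquad 0<\theta<\pi/3 .
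\end{equation}
We write $\nabla^\perp=(\p_{2},-\p_{1})$ and define
\begin{equation}\label{Psi}
\Psi:=(x+\sqrt3)F(y)+\sqrt3\,yU(y)-\frac y{\sqrt3},\qquad
F(y):=\tanh\frac y2,\quad U:=F'=\frac12\sech^2\frac y2 .
\end{equation}
The leading part $xF(y)$ is the stream function of the Schlichting--Bickley jet. Away from the jet, $\Psi$ behaves like the harmonic function $x-y/\sqrt3$, which represents the entrained fluid.

\begin{theo}[Existence and Asymptotic Behavior Result]\label{main}
There is an open set $\mathcal O\subset\{f\in\mathcal F:K(f)>0\}$ with the following properties.
\begin{itemize}
\item[(i)] For every $K>0$, the set $\mathcal O$ contains a force in $C_c^\infty(\R^2)$ with net force $(K,0)$.
\item[(ii)] For every $f\in\mathcal O$, the system \eqref{NS} has a symmetric solution $u\in H^2_{loc}(\R^2)$ with $\nabla u\in L^2(\R^2)$ and
\begin{equation}\label{asym}
\big|u(z)-\mu\,(\nabla_z^\perp\Psi)(\mu z)\big|\le \frac{C}{|z|},\qquad z\in\HH,\quad |z|\ge1,\qquad \mu:=\frac92K(f),
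\end{equation}
where $C$ depends on $f$.
\end{itemize}
\end{theo}

Differentiating \eqref{Psi} gives the exact decay rates.

\begin{coro}[Sharp Decay Result]
The solution in Theorem \ref{main} satisfies, for $s\in\R$ and $0<\alpha<2\pi$,
\begin{gather*}
\lim_{z_1\to+\infty}z_1^{1/3}u_1\big(z_1,sz_1^{2/3}\big)=\Big(\frac{3K^2}{32}\Big)^{1/3}\sech^2\Big(\Big(\frac K{48}\Big)^{1/3}s\Big),\\
\lim_{L\to\infty}L^{2/3}|u(Le^{i\alpha})|=\frac{2}{3\sqrt3}\Big(\frac{9K}2\Big)^{1/3}.
\end{gather*}
\end{coro}

\begin{rema}
Every divergence-free field solves the momentum equation with some force. The content of Theorem \ref{main} is that the jet is the far field of flows with no force outside a compact set, and that it survives all small symmetric changes of the force.
\end{rema}

\begin{rema}
We do not prove that $\mathcal O$ contains all symmetric forces with $K>0$, or all small ones. Non-symmetric forces, which can bend the jet, are not treated.
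\end{rema}

Let us place this result among the earlier works.

\textbf{(I) Some results for plane steady flows.}
Solutions with finite Dirichlet integral go back to Leray \cite{Le}. Their convergence to a constant at infinity was studied by Gilbarg and Weinberger \cite{GiW} and Amick \cite{Am}, and proved in general by Korobkov, Pileckas and Russo \cite{KPR}. For small data and a non-zero limit velocity, existence and asymptotics follow from the Oseen linearization \cite{FS}; see Guillod, Korobkov and Ren \cite{GKR} for compactly supported forces in the whole plane. For zero limit velocity, solutions are known under symmetry with respect to two axes \cite{PR}, and near rotating flows which decay like $|z|^{-1}$ \cite{HW,MT}. In these two settings no net momentum is carried to infinity.

\textbf{(II) Some results for jets.}
The plane jet was found by Schlichting \cite{Sc} and Bickley \cite{Bi} as a solution of the Prandtl equation, and its formal correction was studied by Rubin and Falco \cite{RF}. The work closest to ours is that of Guillod and Wittwer \cite{GW}. They derived a two-term approximate solution of \eqref{NS} with non-zero net force, tested it numerically, and conjectured that it describes true solutions for a large class of data. The use of the coordinates \eqref{coord} and the form of the expansion \eqref{Psi} come from these works. In three dimensions the far field of small solutions is a Landau jet \cite{KS}. That jet is scale invariant, whereas the Reynolds number of the plane jet grows like $|z|^{1/3}$. To our knowledge, no exact solution of \eqref{NS} with a localized force has been shown to have the predicted far field.

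\textbf{(III) Some results based on the quotient.}
Guo and Iyer \cite{GI1,GI2} introduced the quotient $v/u$ to deal with the vanishing of $u$ at a wall. Iyer \cite{Iy} proved the downstream stability of the Blasius layer by a quotient estimate in von Mises variables. Gao, Li and Yao \cite{GLY} combined these two devices with a damping term to obtain higher regularity and exponential convergence for the Prandtl--Hartmann model. Quotients of the stream function were used for the Navier--Stokes equations by Gao and Zhang \cite{GZ} and, on an unbounded domain, by Iyer and Masmoudi \cite{IM}. In all these problems the layer lies under an outer stream of order one. For a jet the outer flow is of lower order, and next to the jet it has an upstream component.

\emph{Our aim is to carry the quotient method, in the form used in \cite{GLY}, from the wall to the free edge of a jet, and so to prove the far field conjectured in \cite{GW} for an open set of symmetric forces.}

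\textbf{Notations:} We write $a\lesssim b$ or $a=O(b)$ when $|a|\le Cb$. The function $\chi$ is a smooth non-increasing cutoff, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We put $\{a,b\}=\nabla^\perp a\cdot\nabla b$, $\curl f=\p_1f_2-\p_2f_1$, and
\[
c=1/\sqrt3,\qquad \rho=e^{-3y/4},\qquad m=r^{-1}e^{y/4},\qquad \kappa=\chi(2y/x).
\]
Functions on $\HH$ are identified with their odd extensions in $z_2$.

\section{Difficulties and outline of the approach}

Let $\phi$ be the perturbation of the stream function and let $\Om=\Delta\phi$, in the coordinates \eqref{coord}. The main part of the linearized equation is
\[
\Delta\Om+F(c\,\p_x+\p_y)\Om-x\,\p_x\big(U\Om-U''\phi\big).
\]
The last term has the unbounded coefficient $x$, which is the local Reynolds number. It also loses a derivative in $x$ and degenerates as $y\to\infty$. Moreover the streamwise velocity $xU-cF$ changes sign near $y=\log x$, so the equation cannot be treated as an evolution in $x$.

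As in \cite{GI1,GLY}, the quotient gives the large term a simple form:
\[
U\Om-U''\phi=Ug,\qquad g=\frac1U\dv\Big(U^2\nabla\frac\phi U\Big).
\]
The multiplier $\phi/U$ grows exponentially in $y$ and is not available here. \textbf{\emph{We use $g$ itself as the multiplier. The large term becomes a total derivative, and since $U''/U\to1$ at the edge of the jet, the viscous term controls both $\nabla\Om$ and $\Om$.}} This bounds $\phi$ by the size of $g$ in the core of the jet.

In the core, high frequencies in $t=\log x$ are controlled by the equation. For the low frequencies we use $W=U\p_y(\phi/U)$. This is the linearized difference of two velocities at equal values of the stream function, as in the von Mises formulation of \cite{Iy,GLY}. Up to small errors it solves $U(\p_t-1)W=W_{yy}$. In the variable $F$ this is a Legendre equation, which reflects the known spectrum of the Barenblatt solution \cite{An}. Its even modes behave like $x,x^{-2},x^{-9},\dots$. The first one changes the net force, and the gap after it is wide enough to close the nonlinear estimate.

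To pass from estimates to existence, we add an artificial damping term which makes the problem coercive, and then remove it by a homotopy. Shifting the weight across the first mode, as in Kondrat'ev's theory \cite{Ko}, shows that the linearized operator has index $-1$. Finally, a computation with three plane waves shows that its kernel can be removed by changing the flow in a compact set.

\section{Solvability of the linearized system around the jet}

For $u=\nabla_z^\perp\psi$ with $\psi$ odd in $z_2$, the equations in \eqref{NS} are equivalent to
\begin{equation}\label{stream}
\Delta_z^2\psi-\{\psi,\Delta_z\psi\}_z=\curl f .
\end{equation}
Fix a smooth positive radial function $J$ with $J=9|z|^{4/3}$ for $|z|\ge1$. We give $\HH$ the metric $J^{-1}|dz|^2$, which equals $dx^2+dy^2$ for $|z|\ge1$. Unless the variable $z$ is indicated, the symbols $\Delta$, $\nabla$, $\dv$, $\{\cdot,\cdot\}$, the $L^2$ norm $\|\cdot\|$ and the pairing $\la\cdot,\cdot\ra$ refer to this metric. In $|z|<1$ we redefine $x\le1$ and $y\ge0$ as smooth functions, and $r$ as a smooth positive radial function with $0\le d\log r/d\log|z|\le1/3$.

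Multiplied by $J^2$, the left side of \eqref{stream} becomes
\[
\N(\psi):=J\Delta(J^{-1}\Delta\psi)-J\{\psi,J^{-1}\Delta\psi\}.
\]
For $r\ge1$ and $\omega=\Delta\psi$, this reads
\begin{equation}\label{N}
\N(\psi)=\Delta\omega-\psi_y\omega_x+\psi_x\omega_y+\frac4{r^2}(x\psi_y-y\psi_x)\omega-\frac8{r^2}(x\omega_x+y\omega_y)+\frac{16}{r^2}\omega .
\end{equation}

\subsection{Construction of the approximate solution}

The profile satisfies
\begin{equation}\label{ids}
2U+F^2=1,\qquad U'=-FU,\qquad U''=(1-3U)U .
\end{equation}
For a function $P(y)$ and $W=U(P/U)'=P'+FP$, we have the identity
\begin{equation}\label{fact}
\mathcal L_\lambda P:=P''''+FP'''+(4-\lambda)UP''+3U'P'+\lambda U''P=\big(W''+(1-\lambda)UW\big)'.
\end{equation}
In the variable $s=F(y)$ one has $ds=U\,dy$ and $-U^{-1}\p_y^2=-\frac12\p_s(1-s^2)\p_s$. The even Legendre polynomials therefore give an orthonormal basis $(e_n)_{n\ge0}$ of $L^2(\R_+;U\,dy)$, with $e_0=1$ and
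\begin{equation}\label{Leg}
-e_n''=\lambda_nUe_n,\qquad e_n'(0)=0,\qquad \lambda_n=n(2n+1)=0,3,10,\dots
\end{equation}

\begin{lemm}\label{approx}
There is a smooth function $\psi_a$ on $\R^2$, odd in $z_2$, such that for $r\ge2$
\begin{equation}\label{res}
|\nabla(\psi_a-\Psi)|\lesssim r^{-1},\qquad |\N(\psi_a)|+|r\p_r\N(\psi_a)|\lesssim r^{-2}\rho .
\end{equation}
Let $A=D\N(\psi_a)$ and $\Om=\Delta\phi$. There are smooth functions $a_1(y),a_2(y)=O(\rho)$ such that for $r\ge2$
\begin{equation}\label{A}
\begin{aligned}
A\phi={}&\Delta\Om+F(c\,\Om_x+\Om_y)-x\p_x(U\Om-U''\phi)+4U\Om+3U'\phi_y\\
&+a_1\Om_x+a_2\phi_x+O\big(r^{-1}(|\Om|+|\nabla\Om|+\rho|\nabla\phi|)\big).
\end{aligned}
\end{equation}
\end{lemm}

\begin{proof}
Call a function of $y$ \emph{decaying} if it and each of its derivatives is bounded by a polynomial times $e^{-y}$ for $y\ge 0$. Let $F_2$ be odd, with $F_2-d$ decaying for some constant $d$. Put
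\begin{gather*}
P_e=x+\sqrt3+\frac{d\,x}{r^2},\qquad P_o=-cy-\frac{3\sqrt3}\pi\theta-\frac{c\,d\,y}{r^2},\\
\psi_a=(1-\chi(r))\Big\{P_e+P_o+\kappa\Big[(F-1)P_e+\sqrt3\,yU+\frac{F_2-d\,F}{x}\Big]\Big\}.
\end{gather*}
The function $P_e+P_o$ is harmonic and vanishes at $\theta=\pi/3$. Where $\kappa=1$, the expression in braces is odd in $y$. Hence the odd extension of $\psi_a$ is smooth. For $r\ge2$, $\Delta\psi_a$ comes only from the term with $\kappa$. On the set $\kappa\ne1$ we have $y\gtrsim r$, so the errors caused by $\kappa$ are $O(r^{-k}\rho)$ for every $k$.

Write $\Psi=xF+F_1$, where $F_1=-cy+\sqrt3(F+yU)$. Up to polynomial factors in $y$ in the remainder,
\[
\psi_a=xF+F_1+x^{-1}\big(F_2-\tfrac{3\sqrt3}\pi y\big)+O(x^{-2}).
\]
Every term of \eqref{N} contains $\omega$. Taylor expansion in $1/x$ thus gives
\[
\N(\psi_a)=x(U'''+FU''+3UU')+\mathcal L_0F_1+x^{-1}(\mathcal L_{-1}F_2+R_2)+O(r^{-2}\rho),
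\]
and $r\p_r$ of the remainder obeys the same bound. Here $R_2$ is odd, decaying and independent of $F_2$.

The first term vanishes by \eqref{ids}. For $P=F_1$ we have $W=c(2-yF)$, which solves $W''+UW=0$. So the second term vanishes by \eqref{fact}. For the third, consider the even solutions of
\[
W''+2UW=\int_y^\infty R_2 .
\]
Each is the sum of an affine function and a decaying one. A non-zero even solution of the homogeneous equation has non-zero slope at infinity: otherwise it would be bounded and orthogonal to all $e_n$, because $2\ne\lambda_n$. We can therefore choose $W$ so that $W-d$ is decaying for some $d$. Then $F_2=U\int_0^yW/U$ is odd, $F_2-d$ is decaying, and $\mathcal L_{-1}F_2=-R_2$. This proves \eqref{res}.

Finally, with $\omega_a=\Delta\psi_a$, the definition of $\psi_a$ gives
\begin{gather*}
\p_y\psi_a=xU+F_1'+O(r^{-1}),\qquad \p_x\psi_a=F+O(r^{-1}),\qquad \omega_a=xU'+O(\rho),\\
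\p_x\omega_a=U'+O(\rho/r),\qquad \p_y\omega_a=xU''+F_1'''+O(\rho/r).
\end{gather*}
Linearizing \eqref{N}, we obtain \eqref{A} with $a_1=-F_1'-cF$ and $a_2=F_1'''$.
\end{proof}

We shall use the weights
\begin{equation}\label{weights}
w=r^{\beta'}(1+r/M)^{\beta-\beta'},\qquad -\tfrac74\le\beta\le\beta'\le\tfrac54,\quad M\ge1 .
\end{equation}
The constants in the lemmas of this section do not depend on $w$. A subscript $\beta$ refers to the weight $w=r^\beta$. With $\Om=\Delta\phi$, set
\[
\mathcal D\phi:=(1+m)(|\Om|+|\nabla\Om|)+r^{-1/4}|\nabla\phi|+e^{-y/4}(|\phi|+|\nabla\phi|).
\]
We define three spaces, whose norms are equivalent to Hilbert norms.
\begin{itemize}
\item $X_w$ consists of the $\phi\in H^3_{loc}(\overline\HH)$ with $\phi=\Om=0$ on $\p\HH$ and $\|\phi\|_{X_w}:=\|w\,\mathcal D\phi\|<\infty$.
\item $Y_w$ is the dual of the space of functions $k$ with $k=0$ on $\p\HH$ and $w^{-1}e^{-y/4}(k,\nabla k)\in L^2$. Its elements are the distributions $h=h_0+\dv\mathbf h$ with $we^{y/4}(h_0,\mathbf h)\in L^2$, and $C_c^\infty(\HH)$ is dense in it.
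\item $D_w=\{\phi\in X_w:A\phi\in Y_w\}$, with the graph norm.
\end{itemize}
The rest of this section proves the following result.

\begin{prop}[Linear solvability]\label{fred}
The operator $A:D_{5/4}\to Y_{5/4}$ is Fredholm of index $-1$.
\end{prop}

\subsection{Energy estimate for the quotient}

We have $|\nabla\log(wU^{1/2})|\le\frac12+C/r$. Fix $x_0\ge2$ such that the square of this bound is at most $\frac12$ for $x\ge x_0$. Then fix a smooth $V_0\ge0$ with bounded support such that
\[
V:=1-3U+V_0\ge1+|\nabla\log(wU^{1/2})|^2\quad\text{on the bounded set }\{x\le x_0\}
\]
for all weights \eqref{weights}. We define
\[
g:=\Om-V\phi,\qquad \ell:=\|wU^{1/2}g\|,\qquad E:=\|w(\Om,\nabla\Om)\|,\qquad E_1:=\|wm(\Om,\nabla\Om)\|.
\]
Outside the support of $V_0$, $g$ is the quantity of Section 2.

\begin{lemm}\label{norms}
For $\phi\in X_w$ we have
\begin{gather}
\|wU^{1/2}(\phi,\nabla\phi,\Om)\|\lesssim\ell,\label{n1}\\
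\big\|wr^{-1/4}\big(\nabla\phi,(1+y)^{-1}\phi\big)\big\|\lesssim E+E_1,\label{n2}\\
\|\phi\|_{X_w}\lesssim E+E_1+\ell.\label{n3}
\end{gather}
\end{lemm}

\begin{proof}
Step 1: Apply \eqref{conj} with $\nu=wU^{1/2}$:
\[
\|\nabla(\nu\phi)\|^2+\int(V-|\nabla\log\nu|^2)\nu^2\phi^2=-\la g,\nu^2\phi\ra .
\]
By the choice of $V_0$, and by \eqref{PT} on the vertical segments with $x\ge x_0$, the left side is at least $\frac14\|\nu\phi\|^2$. Hence $\|\nu\phi\|\lesssim\ell$. The same identity now bounds $\nu\nabla\phi$, and $\Om=g+V\phi$. This gives \eqref{n1}.

Step 2: Let $\nu=wr^{-1/4}$, so that $|\nabla\log\nu|\le2|\nabla\log r|$. By \eqref{conj} and \eqref{Hardy},
\[
\tfrac59\|\nabla(\nu\phi)\|^2\le-\la\Om,\nu^2\phi\ra\lesssim\|\nu(1+y)\Om\|\,\|\nabla(\nu\phi)\| .
\]
Distinguishing the cases $y\le r^{1/4}$ and $y>r^{1/4}$, we see that
\begin{equation}\label{ym}
r^{-1/4}(1+y)\lesssim1+m .
\end{equation}
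Together with \eqref{Hardy}, this gives \eqref{n2}.

Step 3: Let $k=(1-\chi(r))w\phi$. By \eqref{n2}, $\|\Delta k\|\lesssim E+E_1$, and $k/r^2$ and $\nabla k/r$ belong to $L^2$. Odd reflections in the sides of the sector extend $k$ to the whole $(x,y)$-plane, so $\|\nabla^2k\|=\|\Delta k\|$. On each vertical segment with $x\ge2$, apply \eqref{exp} first to $\nabla k$ and then to $k$. The terms on $\{y<1\}$ and on $\{x<2\}$ are bounded by \eqref{n1}. We obtain $\|we^{-y/4}(\phi,\nabla\phi)\|\lesssim E+E_1+\ell$, and \eqref{n3} follows.
\end{proof}

\begin{lemm}\label{energy}
There are $\delta_0,c_0,C>0$ such that, with $\tg:=g+\delta_0m^2\Om$, every $\phi\in X_w$ satisfies
\begin{equation}\label{Garding}
\liminf_{L\to\infty}\ -\big\la A\phi,\chi(r/L)^2w^2\tg\big\ra\ \ge\ c_0\|\phi\|_{X_w}^2-C\ell^2 .
\end{equation}
\end{lemm}

\begin{proof}
The factor $\chi(r/L)^2$ justifies the integrations by parts. Its derivatives produce terms with the same bounds as the derivatives of $w^2$, so we omit it from the notation.

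Let $\chi_0=1-\chi(r)$ and $\ee=\chi_0F(y)(c,1)$. The field $\ee$ is tangent to both sides of the sector, and $|\nabla\ee|\lesssim\rho+r^{-1}$. Put $Z=|\Om|+|\nabla\Om|$ and $Z_0=|\phi|+|\nabla\phi|+|\Om|$. By \eqref{A}, on all of $\HH$,
\[
A\phi=\Delta\Om+\ee\cdot\nabla\Om-\chi_0xU\p_xg+\mathcal R,\qquad
|\mathcal R|\lesssim(\rho+r^{-1})Z+\rho(|\phi|+|\nabla\phi|).
\]

Step 1: We test with $w^2g$. Define
\[
I:=\int w^2\Big\{\rho(Z+Z_0)Z_0+r^{-1}\big(ZZ_0+|\nabla\phi|^2\big)\Big\}.
\]
Since $\rho\lesssim e^{-y/4}U^{1/2}$, the first part of $I$ is at most $C\ell\|\phi\|_{X_w}$ by \eqref{n1}. The second part is at most $C_R\ell\|\phi\|_{X_w}$ on $\{r<R\}$. On $\{r>R\}$ it is at most $CR^{-1/2}\|\phi\|_{X_w}^2$, by \eqref{n2} and the following consequence of \eqref{ym}:
\[
r^{-1}Z|\phi|\lesssim r^{-1/2}\cdot(1+m)Z\cdot r^{-1/4}(1+y)^{-1}|\phi| .
\]
Thus $I\le\delta\|\phi\|_{X_w}^2+C_\delta\ell^2$ for every $\delta>0$.

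The large term is a total derivative:
\[
\la\chi_0xU\p_xg,w^2g\ra=-\frac12\int\p_x(\chi_0xw^2)Ug^2=O(\ell^2).
\]
Also $\la\mathcal R,w^2g\ra=O(I)$. In the other terms we write $g=\Om-\phi+(1-V)\phi$, where $1-V$ and its gradient are $O(\rho)$. Since $\phi=\Om=0$ on the boundary,
\begin{gather*}
-\la\Delta\Om,w^2\Om\ra=\|w\nabla\Om\|^2+O(I),\qquad
\la\Delta\Om,w^2\phi\ra=\la\Om,\Delta(w^2\phi)\ra=\|w\Om\|^2+O(I),\\
\la\Delta\Om+\ee\cdot\nabla\Om,w^2(1-V)\phi\ra=O(I),\qquad
\la\ee\cdot\nabla\Om,w^2\Om\ra=-\frac12\int\dv(w^2\ee)\Om^2=O(I).
\end{gather*}
For the remaining term, the tangency of $\ee$ allows a second integration by parts without boundary terms:
\[
\la\ee\cdot\nabla\Om,w^2\phi\ra
=\int\Big\{\nabla\phi\cdot\nabla(w^2\ee)\nabla\phi-\dv(w^2\ee)\Big(\frac12|\nabla\phi|^2+\Om\phi\Big)\Big\}=O(I).
\]
Adding these relations, we get
\begin{equation}\label{G1}
-\la A\phi,w^2g\ra\ge E^2-\delta\|\phi\|_{X_w}^2-C_\delta\ell^2 .
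\end{equation}

Step 2: We test with $w^2m^2\Om$. By \eqref{conj},
\[
-\la\Delta\Om+\ee\cdot\nabla\Om,w^2m^2\Om\ra
=\|\nabla(wm\Om)\|^2+\int\Big(\frac14-\frac1{16}+O(\rho+r^{-1})\Big)w^2m^2\Om^2 .
\]
Note that $\rho m^2\lesssim1$ and $(rU+\rho)m\lesssim U^{1/2}$. In the large term we integrate the part containing $\Om_x$ by parts, and use \eqref{n1} for the part containing $(V\phi)_x$. This gives
\[
|\la\chi_0xU\p_xg,w^2m^2\Om\ra|\lesssim E^2+\ell E_1 .
\]
The other terms with the factor $\rho$ have the same bound. Those with the factor $r^{-1}$ are at most $CR^{-1}E_1^2+C_RE^2$. Taking $R$ large, we find $c_1>0$ such that
\begin{equation}\label{G2}
-\la A\phi,w^2m^2\Om\ra\ge c_1E_1^2-C(E^2+\ell^2).
\end{equation}
Add $\delta_0$ times \eqref{G2} to \eqref{G1}, with $\delta_0$ small. Then use \eqref{n3} and choose $\delta$ small.
\end{proof}

We now introduce the damped operators
\[
A_\Lambda\phi:=A\phi-\Lambda U\tg,\qquad \Lambda\ge0 .
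\]
The map $\phi\mapsto U\tg$ is bounded from $X_w$ to $Y_w$. Moreover $\|we^{-y/4}(\tg,\nabla\tg)\|\lesssim\|\phi\|_{X_w}$, so
\begin{equation}\label{pair}
|\la h,w^2\tg\ra|\lesssim\|h\|_{Y_w}\|\phi\|_{X_w}.
\end{equation}
The damping adds $\Lambda\|wU^{1/2}\tg\|^2\ge0$ to the left side of \eqref{Garding}. Therefore
\begin{equation}\label{G3}
\|\phi\|_{X_w}\lesssim\|A_\Lambda\phi\|_{Y_w}+\ell,\qquad\phi\in D_w .
\end{equation}

\begin{lemm}\label{damped}
There is $\Lambda_0>0$ such that $A_{\Lambda_0}:D_{-7/4}\to Y_{-7/4}$ is bijective.
\end{lemm}

\begin{proof}
Let $w=r^{-7/4}$ and $\widetilde V=V/(1+\delta_0m^2)$, so that $\tg=(1+\delta_0m^2)(\Delta-\widetilde V)\phi$. The negative part of $\widetilde V$ vanishes for $x\le x_0$ and is at most $(3U-1)_+$. By \eqref{PT},
\begin{equation}\label{Vpos}
\|\nabla k\|^2+\int\widetilde Vk^2\ge\tfrac59\|\nabla k\|^2\qquad\text{if }k=0\text{ on }\p\HH .
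\end{equation}
This has two consequences.

First, the map $\phi\mapsto\tg$ is injective on $X_w$. Indeed, if $\tg=0$, then \eqref{conj} with $\nu=r^{-2}$, \eqref{Vpos} and \eqref{Hardy} give $(\frac59-\frac49)\|\nabla(\nu\phi)\|^2\le0$.

Second, every function in $C_c^\infty(\HH)$ equals $w^2\tg$ for some $\phi\in X_w$. The Lax--Milgram theorem gives a solution with $\phi=0$ on $\p\HH$ and $\nabla\phi\in L^2$. Outside a compact subset of $\HH$ we have $\Om=\widetilde V\phi$. So $\Om=0$ on $\p\HH$, and $\mathcal D\phi\lesssim|\phi|+|\nabla\phi|$ outside that compact set. By \eqref{Hardy}, $\phi\in X_w$.

Now $\ell\le\|wU^{1/2}\tg\|+C\|wr^{-2}\Om\|$, and $\phi\mapsto wr^{-2}\Om$ is compact from $X_w$ to $L^2$. By the injectivity and Lemma \ref{abstract}(a),
\[
\ell\le\delta\|\phi\|_{X_w}+C_\delta\|wU^{1/2}\tg\|\qquad\text{for every }\delta>0 .
\]
For large $\Lambda_0$, the left side of \eqref{Garding} with $A_{\Lambda_0}$ in place of $A$ is therefore at least $\frac12c_0\|\phi\|_{X_w}^2$. This proves injectivity of $A_{\Lambda_0}$.

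For surjectivity, apply Lemma \ref{abstract}(b) to the form $-\la A_{\Lambda_0}\phi,w^2\tg(\phi')\ra$, with the test space $\{\phi'\in X_w:w^2\tg(\phi')\in C_c^\infty(\HH)\}$. By \eqref{pair} and the second consequence above, for each $h\in Y_w$ there is $\phi\in X_w$ with $A_{\Lambda_0}\phi=h$ in distributions. This $\phi$ lies in $D_w$.
\end{proof}

\subsection{Estimate in the von Mises variable}

In this subsection $0\le\Lambda\le\Lambda_0$, $\phi\in D_w$ and $A_\Lambda\phi=h=h_0+\dv\mathbf h$, where $\|we^{y/4}(h_0,\mathbf h)\|\lesssim\|h\|_{Y_w}$. Fix $x_1\ge x_0$ such that $V_0=0$ for $x\ge x_1$. For $x\ge x_1$ put $t=\log x$ and
\[
n_\phi(x):=\|\mathcal D\phi(x,\cdot)\|_{L^2_y},\qquad n_h(x):=\|e^{y/4}(h_0,\mathbf h)(x,\cdot)\|_{L^2_y}.
\]
Products with $\kappa$ are extended by zero to all $y>0$. We define $\Phi$ and $W$ by
\[
\Phi_y=-\int_y^\infty\kappa\Om\,dy',\qquad \Phi|_{y=0}=0,\qquad W=U\p_y(\Phi/U)=\Phi_y+F\Phi .
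\]
We shall often use the identity
\begin{equation}\label{dx}
\p_xk=(\p_t+1)(x^{-1}k).
\end{equation}

\begin{lemm}\label{reduce}
The differences $\kappa\phi_y-\Phi_y$ and $\kappa\phi-\Phi$ have the form
\begin{equation}\label{diff}
P_0+\p_tP_1,\qquad |P_j|\lesssim(1+y)x^{-1/4}n_\phi(x).
\end{equation}
Moreover $W_y|_{y=0}=0$, and
\begin{equation}\label{Weq}
W_{yy}-U(\p_t+\Lambda-1)W=\sum_{j=0}^2\p_t^jH_j,\qquad
\|e^{y/16}H_j(x,\cdot)\|_{L^2_y}\lesssim x^{-1/4}n_\phi(x)+n_h(x).
\end{equation}
\end{lemm}

\begin{proof}
Step 1: We have $(\kappa\phi_y)_y-\kappa\Om=-(\kappa\phi_x)_x+\nabla\kappa\cdot\nabla\phi$. Hence
\[
\kappa\phi_y-\Phi_y=(\p_t+1)\Big(\frac1x\int_y^\infty\kappa\phi_x\,dy'\Big)-\int_y^\infty\nabla\kappa\cdot\nabla\phi\,dy' .
\]
The term in parentheses and the last integral are $O(x^{-1/2}\|\nabla\phi\|_{L^2_y})=O(x^{-1/4}n_\phi)$. Next,
\[
\kappa\phi-\Phi=\int_0^y(\kappa\phi_y-\Phi_y)\,dy'+\int_0^y\kappa_y\phi\,dy' .
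\]
The last integral vanishes for $y<x/2$ and is $O(x^{1/2}\|\nabla\phi\|_{L^2_y})$ otherwise. This proves \eqref{diff}.

Step 2: As in \eqref{fact}, the $y$-derivative of the left side of \eqref{Weq} is
\[
\Phi_{yyyy}+F\Phi_{yyy}+4U\Phi_{yy}+3U'\Phi_y-(\p_t+\Lambda)(U\Phi_{yy}-U''\Phi).
\]
Recall that $\Phi_{yy}=\kappa\Om$. By \eqref{A}, this expression differs from $\kappa h$ by terms of three kinds:
\begin{itemize}
\item $\kappa\Om_{xx}$, $\kappa(cF+a_1)\Om_x$ and $\kappa a_2\phi_x$, to which we apply \eqref{dx};
\item the remainder in \eqref{A}, the term $\Lambda\delta_0\kappa Um^2\Om$, and the commutators with $\kappa$;
\item $3U'(\kappa\phi_y-\Phi_y)$ and $(\p_t+\Lambda)U''(\kappa\phi-\Phi)$, to which we apply \eqref{diff}.
\end{itemize}
The difference is thus $\sum_{j\le2}\p_t^jk_j$, where
\[
|k_j|\lesssim \mathbf 1_{\{y<x\}}\,r^{-1}\big(|\Om|+|\nabla\Om|+\rho|\phi|+\rho|\nabla\phi|\big)+\rho\,x^{-1/4}n_\phi .
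\]
Since $r^{-1}e^{y/8}=r^{-1/2}m^{1/2}$, we get $\|e^{y/8}k_j\|_{L^2_y}\lesssim x^{-1/4}n_\phi$.

Write $\kappa h=\kappa h_0-\nabla\kappa\cdot\mathbf h+\dv(\kappa\mathbf h)$, apply \eqref{dx} once more, and integrate from $y$ to $\infty$. No constant of integration appears, because $\Phi$ does not depend on $y$ for $y\ge x$, so that the left side of \eqref{Weq} decays in $y$. This proves \eqref{Weq}. Finally, $W_y=\kappa\Om+F\Phi_y+U\Phi$ vanishes at $y=0$.
\end{proof}

Let $\hw=x^{1/2}w(x)$, regarded as a function of $t$, and let $\chi_1=1-\chi(x/x_1)$. Since $x\le r\le2x$, the norms $\|wk\|_{L^2(dx\,dy)}$ and $\|\hw k\|_{L^2(dt\,dy)}$ are equivalent. We define the weak seminorm
\[
\ell_w^-(\phi):=\|\hw\chi_1W\|_{H^{-2}(\R_t;L^2(U\,dy))}.
\]
By \eqref{diff}, $\ell_w^-(\phi)\lesssim\|\phi\|_{X_w}$. The next lemma replaces $\ell$ by $\ell^-_w$ in \eqref{G3}.

\begin{lemm}\label{freq}
There is $R_*>0$ such that
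\begin{equation}\label{G4}
\|\phi\|_{X_w}\lesssim\|A_\Lambda\phi\|_{Y_w}+\ell_w^-(\phi)+\|\phi\|_{H^2(r<R_*)},\qquad\phi\in D_w .
\end{equation}
\end{lemm}

\begin{proof}
Let $y_1\ge1$ and $R\ge2x_1+2y_1$. Consider $G=\hw(1-\chi(x/R))g$ on $\R_t\times(0,y_1)$. Since $U^{1/2}|g|\lesssim e^{-y/4}\mathcal D\phi$, we may fix $y_1$ so large that \eqref{G3} gives
\begin{equation}\label{G5}
\|\phi\|_{X_w}\lesssim\|h\|_{Y_w}+\|G\|_{L^2_tL^2_y}+C_R\|\phi\|_{H^2(r<4R)} .
\end{equation}
Put $B=\|\phi\|_{X_w}+\|h\|_{Y_w}$. Clearly $\|G\|_{L^2_tH^1_y}\lesssim B$.

Solve the equation $A_\Lambda\phi=h$ for $\p_tg$, and apply \eqref{dx} to $\Om_{xx}$ and to the $x$-derivative in $\dv\mathbf h$. We obtain
\[
\p_tG=G_1+\p_tG_2,\qquad \|G_1\|_{L^2_tH^{-1}_y}\lesssim B,\qquad\|G_2\|_{L^2_tL^2_y}\lesssim R^{-1}B .
\]
On the support of $G$ we have $\kappa=1$, and hence $Ug=\p_y(UW)-U''(\phi-\Phi)$. By \eqref{diff},
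\[
\|G\|_{H^{-2}_tH^{-1}_y}\lesssim\ell_w^-(\phi)+R^{-1/4}B .
\]
Take the Fourier transform in $t$. Use the equation for $\p_tG$ at frequencies above $N\ge1$, and the last bound at frequencies below $N$. This yields
\[
\|G\|_{L^2_tH^{-1}_y}\lesssim\big(N^{-1}+N^2R^{-1/4}\big)B+N^2\ell_w^-(\phi).
\]
On $(0,y_1)$ we have $\|G\|_{L^2_y}\le\delta\|G\|_{H^1_y}+C_\delta\|G\|_{H^{-1}_y}$. Choose $\delta$ small, then $N$ large, then $R$ large. The multiple of $\|\phi\|_{X_w}$ is absorbed in \eqref{G5}.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{fred}}]
Step 1: We solve \eqref{Weq} mode by mode. Let $W_n=\chi_1\int_0^\infty We_nU\,dy$. By \eqref{Leg},
\begin{equation}\label{ODE}
(\p_t+\lambda_n+\Lambda-1)W_n=S_n\quad\text{on }\R,
\end{equation}
where $S_n$ collects the terms with $H_j$ and with $\p_t\chi_1$. Both $W_n$ and $S_n$ vanish for $x<x_1$.

The functions $(1+\lambda_n)^{-1/2}e_n$ are orthonormal for the form $\int(k_y^2+Uk^2)\,dy$, and this form controls $\int e^{-y/8}k^2dy$. By Bessel's inequality, for $-\frac74\le\beta\le\frac54$ and $\sigma=\beta+\frac12$,
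\begin{equation}\label{Sn}
\sum_n\frac{\|e^{\sigma t}S_n\|_{H^{-2}}^2}{1+\lambda_n}\lesssim\int_{x_1}^\infty x^{2\beta}\big(x^{-1/2}n_\phi^2+n_h^2\big)dx,
\end{equation}
whenever the right side is finite. If $\lambda_n+\Lambda-1>\sigma$, Duhamel's formula gives
\begin{equation}\label{Duh}
\|e^{\sigma t}W_n\|_{H^{-2}}\le(\lambda_n+\Lambda-1-\sigma)^{-1}\|e^{\sigma t}S_n\|_{H^{-2}} .
\end{equation}
Since $\sigma\le\frac74<\lambda_1-1$, this applies to all $n\ge1$. It applies to $n=0$ when $\beta<-\frac32$.

Step 2: We compute the index for $\beta=-\frac74$. Split the integral in \eqref{Sn} at $x=R$, and use local elliptic regularity for $x<R$. Then \eqref{Duh} gives
\[
\ell_\beta^-(\phi)\lesssim R^{-1/4}\|\phi\|_{X_\beta}+C_R\big(\|h\|_{Y_\beta}+\|\phi\|_{H^2(r<4R)}\big).
\]
With \eqref{G4} and $R$ large, we conclude that
\[
\|\phi\|_{D_{-7/4}}\lesssim\|A_\Lambda\phi\|_{Y_{-7/4}}+\|\phi\|_{H^2(r<4R)},\qquad 0\le\Lambda\le\Lambda_0 .
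\]
The last seminorm is compact on $D_{-7/4}$. By Lemmas \ref{abstract}(c) and \ref{damped}, the operator $A:D_{-7/4}\to Y_{-7/4}$ is Fredholm of index $0$.

Step 3: We identify the growing mode. Let $\phi_*=3z\cdot\nabla_z\psi_a$, which equals $r\p_r\psi_a$ for $r\ge1$. The scale invariance of \eqref{stream} gives $A\phi_*=(r\p_r+4)\N(\psi_a)$ for $r\ge1$. So $A\phi_*\in Y_{5/4}$ by \eqref{res}. We also have
\[
\Delta\phi_*=x(F+yU)''+O(\rho),\qquad |\nabla\phi_*|\lesssim1+r\rho .
\]
Hence $\phi_*\in X_\beta$ for $\beta<-\frac32$, and $\phi_*\notin X_{5/4}$. For $P=F+yU$ one has $P'+FP=1$. The function $W$ associated with $\phi_*$ is therefore $e^t+O(1)$.

Step 4: Let $\phi\in D_{-7/4}$ and $A\phi\in Y_{5/4}$. We claim that $\phi\in D_{5/4}\oplus\R\phi_*$. We raise $\beta$ from $-\frac74$ to $\frac54$ in fifteen steps of size $\frac15$; the value $-\frac32$ is never met.

Suppose that $\phi\in X_\beta$, and put $\beta'=\beta+\frac15$ and $\sigma'=\beta'+\frac12$. The right side of \eqref{Sn} is finite with $\beta'$ in place of $\beta$. If $\beta'<-\frac32$, then \eqref{Duh} shows that $\ell_{\beta'}^-(\phi)<\infty$. If $\beta'>-\frac32$, we use \eqref{Duh} for $n\ge1$ and solve \eqref{ODE} for $n=0$ by the Fourier transform. This gives a constant $a$ such that
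\[
e^{\sigma't}(W_0-a\chi_1e^t)\in H^{-2}(\R).
\]
If $\beta>-\frac32$, then $a=0$, because $\ell_\beta^-(\phi)<\infty$. At the single step with $\beta<-\frac32<\beta'$, we have $\sigma'<0$ and we replace $\phi$ by $\phi-a\phi_*$. In all cases we arrive at $\ell_{\beta'}^-(\phi)<\infty$.

Now apply \eqref{G4} with the weight \eqref{weights}. For fixed $M$ we have $X_w=X_\beta$, and the right side of \eqref{G4} is bounded uniformly in $M$. Letting $M\to\infty$ gives $\phi\in X_{\beta'}$. This proves the claim.

Step 5: By Steps 3 and 4, the preimage of $Y_{5/4}$ in $D_{-7/4}$ is exactly $D_{5/4}\oplus\R\phi_*$. The range $A(D_{-7/4})$ is closed and of finite codimension in $Y_{-7/4}$, and $Y_{5/4}$ is dense in $Y_{-7/4}$. So the intersection of this range with $Y_{5/4}$ has the same codimension in $Y_{5/4}$. Thus $A:D_{5/4}\oplus\R\phi_*\to Y_{5/4}$ has index $0$, and its restriction to $D_{5/4}$ has index $-1$.
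\end{proof}

\section{Existence and asymptotic behavior of the Navier--Stokes flow}

In this section $X,Y,D$ denote the spaces with $\beta=\frac54$.

\subsection{Nonlinear estimate and net force}

Let $Q(\phi,\phi')=-J\{\phi,J^{-1}\Delta\phi'\}$, so that $\N(\psi_a+\phi)=\N(\psi_a)+A\phi+Q(\phi,\phi)$. By \eqref{res}, $\N(\psi_a)\in Y$. The functional
\[
\M(h):=2\la h,J^{-1}z_2\ra
\]
is bounded on $Y$, and $\M(J^2\curl f)=\int_{\R^2}z_2\curl f\,dz=K(f)$.

\begin{lemm}\label{nonlin}
For $\phi,\phi'\in X$ we have
\begin{equation}\label{Q}
\|r\nabla\phi\|_{L^\infty}\lesssim\|\phi\|_X,\qquad\|Q(\phi,\phi')\|_Y\lesssim\|\phi\|_X\|\phi'\|_X .
\end{equation}
Moreover $\M(\N(\psi_a+\phi))=\frac29$ for every $\phi\in D$.
\end{lemm}

\begin{proof}
The norm of $X$ controls $r\nabla\phi$, $r\Om$ and $r\nabla\Om$ in $L^2$. Elliptic estimates on unit balls give the first bound. With $\Om'=\Delta\phi'$, we have
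\[
Q(\phi,\phi')=-\dv(\Om'\nabla^\perp\phi)+\Om'\nabla^\perp\phi\cdot\nabla\log J .
\]
Hence $\|Q(\phi,\phi')\|_Y\lesssim\|r^{5/4}m\Om'\|\,\|r\nabla\phi\|_{L^\infty}$, which is the second bound.

Let $u=\nabla_z^\perp(\psi_a+\phi)$ and $v^L=\nabla_z^\perp(z_2\chi(|z|/L))$. Integration by parts gives
\[
\M(\N(\psi_a+\phi))=-\lim_{L\to\infty}\int_{\R^2}\big(u\cdot\Delta_zv^L+u\otimes u:\nabla_zv^L\big)dz .
\]
The integrand is supported in the annulus $L\le|z|\le2L$, where $\nabla_z^jv^L=O(L^{-j})$. Let $u^0$ be the symmetric field equal to $(U/(3x),0)$ in $\HH$. In $L^2(dz)$ of the annulus, $u^0$ has norm $O(L^{1/2})$. By \eqref{res} and \eqref{Q}, $u-u^0=O(|z|^{-2/3})$, so it has norm $O(L^{1/3})$. Only $u^0\otimes u^0$ contributes to the limit.

Since $\p_{z_1}v^L_1=L^{-1}(\chi'(|z|/L)+O(\theta))$ and $dz=9r^4dx\,dy$, the limit equals
\[
-2\int_0^\infty U^2dy\int_0^\infty\frac{x^2}{L}\chi'\Big(\frac{x^3}L\Big)dx=2\cdot\frac13\cdot\frac13=\frac29 .\qedhere
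\]
\end{proof}

For $b\in C_c^\infty(\HH)$, let $A_b=D\N(\psi_a+b)$. The difference $A_b-A:D\to Y$ is compact, so $A_b$ has index $-1$. Applying Lemma \ref{nonlin} to $b+s\phi$ for all real $s$, we see that
\begin{equation}\label{Y0}
A_b\phi,\ Q(\phi,\phi)\in Y^0:=\ker\M\qquad\text{for all }\phi\in D .
\end{equation}

\subsection{Removal of the kernel}

\begin{prop}\label{generic}
There is $b\in C_c^\infty(\HH)$ such that $A_b:D\to Y^0$ is an isomorphism.
\end{prop}

\begin{proof}
Choose $b$ for which $\dim\ker A_b$ is smallest. Since $A_b:D\to Y^0$ has index $0$, it suffices to show that the kernel is trivial. Suppose that it contains $\phi\ne0$.

In this proof all derivatives and integrals are taken in $z$, and we divide elements of $Y$ by $J^2$. Then
\[
A_b=\Delta^2-B_{\psi_a+b},\qquad B_a\varphi:=\{a,\Delta\varphi\}+\{\varphi,\Delta a\}.
\]
The cokernel of $A_b$ in $Y$ has dimension at least two. So the range is annihilated by a function $\eta\in H^1_{loc}(\overline\HH)$ which vanishes on $\p\HH$ and is not a multiple of $z_2$. By ellipticity, $\phi$ and $\eta$ are smooth in $\HH$. Let $v=\nabla^\perp\phi$, and let $S$ be the symmetric part of $\nabla\nabla^\perp\eta$. The matrix $S$ has zero trace.

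Step 1: We derive a cubic identity from the minimality. Let $\Pi$ be a projection of $D$ onto $\ker A_b$ defined by pairings with functions in $C_c^\infty(\HH)$. Let $T:Y\to D$ be bounded with $TA_b=I-\Pi$. For $a\in C_c^\infty(\HH)$ and small $s$,
\[
\ker(A_b-sB_a)\subset(I-sTB_a)^{-1}\ker A_b .
\]
By minimality the two spaces are equal. Hence $sB_a(I-sTB_a)^{-1}\phi$ lies in the range of $A_b$. Pairing with $\eta$ and taking the coefficient of $s^3$, we get $\int\eta\,B_aTB_aTB_a\phi=0$. By polarization and complex linearity,
\begin{equation}\label{cubic}
\sum_{(i,j,k)}\int\eta\,B_{a_k}TB_{a_j}TB_{a_i}\phi\,dz=0
\end{equation}
for all complex $a_1,a_2,a_3\in C_c^\infty(\HH)$. The sum runs over the permutations of $(1,2,3)$.

Step 2: We insert three plane waves. Let $\xi_1+\xi_2+\xi_3=0$ with $\xi_1\times\xi_2\ne0$. Put $\mathsf e_\xi=\exp(\mathrm i\tau\xi\cdot z)$ and $a_j=a\,\mathsf e_{\xi_j}$ with $a\in C_c^\infty(\HH)$, and let $\tau\to\infty$.

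Let $\xi\ne0$, and let $k_\tau$ be bounded in $C_c^\infty$ with fixed support. Since $A_b$ has principal symbol $|\xi|^4$, the equation $A_b\varphi=\tau^4k_\tau\mathsf e_\xi$ can be solved recursively in powers of $1/\tau$, with compactly supported amplitudes, up to any order. Also, $\Pi$ of such an oscillating function is $O(\tau^{-N})$ for every $N$. Therefore
\[
T(\tau^4k_\tau\mathsf e_\xi)=\big(|\xi|^{-4}k_\tau+O(\tau^{-1})\big)\mathsf e_\xi+O(\tau^{-N}),
\]
where the first error is in $C_c^\infty$ and the second is in $D$. The amplitudes of the leading terms are now found in turn:
\begin{align*}
TB_{a_i}\phi&\sim-\mathrm i\tau^{-1}\frac{v\cdot\xi_i}{|\xi_i|^2}\,a\,\mathsf e_{\xi_i},\\
TB_{a_j}TB_{a_i}\phi&\sim-\mathrm i\tau^{-1}\frac{v\cdot\xi_i}{|\xi_i|^2}\,\frac{(\xi_i\times\xi_j)(|\xi_i|^2-|\xi_j|^2)}{|\xi_k|^4}\,a^2\,\mathsf e_{-\xi_k}.
\end{align*}
The transpose of $B_{a_k}$ sends $\eta$ to
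\[
\Delta\{\eta,a_k\}+\{\Delta a_k,\eta\}=\{\Delta\eta,a_k\}+2\sum_{l=1}^2\{\p_l\eta,\p_la_k\}
\sim-2\tau^2(\xi_k\cdot S\xi_k)\,a\,\mathsf e_{\xi_k}.
\]
Divide \eqref{cubic} by $\tau$ and pass to the limit. The function $a$ is arbitrary, and $\xi_i\times\xi_j$ has the same value for the three cyclic permutations. So at every point of $\HH$,
\begin{equation}\label{triad}
\sum_{(i,j,k)\ \mathrm{cyclic}}\big(|\xi_i|^2-|\xi_j|^2\big)\Big(\frac{v\cdot\xi_i}{|\xi_i|^2}+\frac{v\cdot\xi_j}{|\xi_j|^2}\Big)\frac{\xi_k\cdot S\xi_k}{|\xi_k|^4}=0 .
\end{equation}

Step 3: Let $\xi,\xi'$ be orthonormal, and take $\xi_1=\xi$, $\xi_2=-\xi-\delta\xi'$, $\xi_3=\delta\xi'$. The term of \eqref{triad} with $k=3$ is $O(\delta)$. Up to $O(\delta)$, the other two add up to
\[
\Big(\frac{v\cdot\xi'}\delta-v\cdot\xi\Big)\xi\cdot S\xi-\Big(\frac{v\cdot\xi'}\delta+v\cdot\xi\Big)\big(\xi\cdot S\xi+2\delta\,\xi\cdot S\xi'\big).
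\]
Letting $\delta\to0$ gives $\xi\cdot Sv=0$ for every $\xi$. A non-zero symmetric $2\times2$ matrix with zero trace is invertible. So at each point $v=0$ or $S=0$.

The vector $\mathbf k=(\phi-\mathrm{const},\Delta\phi)$ satisfies $|\Delta\mathbf k|\lesssim|\mathbf k|+|\nabla\mathbf k|$ locally. By unique continuation \cite{Ar}, such a vector vanishes identically if it vanishes on an open set. Since $\phi\ne0$, the set $\{v\ne0\}$ is dense, and hence $S\equiv0$. Thus $\nabla^\perp\eta$ is a rigid motion, and $\eta$ is a multiple of $|z|^2$ plus an affine function. As $\eta=0$ on $\p\HH$, it is a multiple of $z_2$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix $b$ as in Proposition \ref{generic}. By \eqref{Q}, \eqref{Y0} and the contraction principle, there is $\varepsilon>0$ such that
\begin{equation}\label{fix}
A_b\phi+Q(\phi,\phi)=h
\end{equation}
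has a solution $\phi\in D$ whenever $h\in Y^0$ and $\|h\|_Y<\varepsilon$.

For $f\in\mathcal F$ with $K(f)>0$, put
\[
\mu=\tfrac92K(f),\qquad \widetilde f(z)=\mu^{-3}f(z/\mu),\qquad h_f=J^2\curl\widetilde f-\N(\psi_a+b).
\]
The map $f\mapsto\exp(|z|^{1/3})\widetilde f$ is continuous into $L^2(\R^2)$, so $f\mapsto h_f$ is continuous into $Y$. Since $K(\widetilde f)=\frac29$, Lemma \ref{nonlin} gives $h_f\in Y^0$. We define the open set
\[
\mathcal O:=\{f\in\mathcal F:\ K(f)>0,\ \|h_f\|_Y<\varepsilon\}.
\]

To prove (i), use density to choose $k\in C_c^\infty(\HH)$ with $\M(k)=\frac29$ and $\|k-\N(\psi_a+b)\|_Y<\varepsilon$. Extend $k$ oddly and set
\[
f^0=\Big(-\int_{-\infty}^{z_2}J^{-2}k\,dz_2',\ 0\Big).
\]
Because $k$ is odd, $f^0$ is symmetric, smooth and compactly supported. It satisfies $J^2\curl f^0=k$. Hence $\mu^3f^0(\mu z)$ belongs to $\mathcal O$ for every $\mu>0$, and its net force is $\frac29\mu$.

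To prove (ii), let $f\in\mathcal O$ and let $\phi$ solve \eqref{fix} with $h=h_f$. Since $\phi=\Delta\phi=0$ on $\p\HH$, the odd extension of $\psi=\psi_a+b+\phi$ belongs to $H^3_{loc}(\R^2)$. It solves \eqref{stream} in $\R^2$ with the force $\widetilde f$. So $\widetilde u=\nabla_z^\perp\psi$ solves the Navier--Stokes equations with this force and some pressure.

We have $\nabla_z^2\psi_a\in L^2(\R^2)$ from the explicit formula, and $\nabla_z\phi,\Delta_z\phi\in L^2(\R^2)$ because $\phi\in X$. Thus $\nabla_z\widetilde u\in L^2(\R^2)$. For large $|z|$, \eqref{res} and \eqref{Q} give
\[
|\widetilde u-\nabla_z^\perp\Psi|=\frac{|\nabla(\psi-\Psi)|}{3r^2}\lesssim r^{-3}=|z|^{-1}.
\]
The field $u(z)=\mu\widetilde u(\mu z)$ solves \eqref{NS} with the force $f$ and satisfies \eqref{asym}. The proof of Theorem \ref{main} is complete. \qed

\appendix
\section{Some auxiliary inequalities}

For $k=0$ on $\p\HH$ and a smooth positive weight $\nu$, integration by parts gives
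\begin{equation}\label{conj}
-\la\Delta k,\nu^2k\ra=\|\nabla(\nu k)\|^2-\|k\nabla\nu\|^2 .
\end{equation}
Wherever we use it, $\nu\nabla k$, $k\nabla\nu$ and $\nu k/r$ belong to $L^2$, so it is justified with the cutoffs $\chi(r/L)$.

\begin{lemm}
For $k=0$ on $\p\HH$,
\begin{equation}\label{Hardy}
\|k\nabla\log r\|\le\tfrac13\|\nabla k\|,\qquad\|k/r\|\lesssim\|k/(1+y)\|\lesssim\|\nabla k\| .
\end{equation}
For $k\in H^1_0(\R_+)$,
\begin{equation}\label{PT}
\int_0^\infty\big(k_y^2+(1-3U)k^2\big)dy\ge\frac34\int_0^\infty k^2dy,\qquad
\int_0^\infty(3U-1)_+k^2dy\le\frac49\int_0^\infty k_y^2dy .
\end{equation}
For $k\in H^1(0,L)$, uniformly in $L\ge1$,
\begin{equation}\label{exp}
\int_0^Le^{-y/2}k^2dy\lesssim\int_0^1k^2dy+\int_0^Le^{-y/2}k_y^2dy .
\end{equation}
\end{lemm}

\begin{proof}
Both sides of the first inequality in \eqref{Hardy} are conformally invariant. It follows from Wirtinger's inequality on the half circles $|z|=\mathrm{const}$ and from $|\nabla_z\log r|\le1/(3|z|)$. The second follows from Hardy's inequality on vertical segments and Poincar\'e's inequality near the origin.

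The positive function $P=FU^{1/2}$ solves $-P''+(1-3U)P=\frac34P$. So the two sides of the first inequality in \eqref{PT} differ by $\int P^2|(k/P)_y|^2dy$. For the second, note that $3U-1\le\frac12$, that $3U-1<0$ for $y\ge\frac43$, and that $k(y)^2\le y\int k_y^2$.

Finally, $\frac12\int_0^Le^{-y/2}k^2\le k(0)^2+2\int_0^Le^{-y/2}kk_y$. The Cauchy--Schwarz and trace inequalities give \eqref{exp}.
\end{proof}

\section{Some facts from functional analysis}

We use the following classical results.

\begin{lemm}\label{abstract}
Let $\mathcal X,\mathcal Y,\mathcal Z$ be Hilbert spaces, and let $\mathcal K:\mathcal X\to\mathcal Z$ be compact.
\begin{itemize}
\item[(a)] (Ehrling's lemma.) If $T:\mathcal X\to\mathcal Y$ is bounded and injective, then $\|\mathcal K\phi\|\le\delta\|\phi\|+C_\delta\|T\phi\|$ for every $\delta>0$.
\item[(b)] (Lions \cite[Chapter III]{Li}.) Let $\mathcal X_0$ be a subspace of $\mathcal X$, and let $B$ be bilinear on $\mathcal X\times\mathcal X_0$. Suppose that, for every $\phi'\in\mathcal X_0$, $B(\cdot,\phi')$ is continuous and $B(\phi',\phi')\ge c_0\|\phi'\|^2$, where $c_0>0$. Then every bounded linear functional on $\mathcal X_0$ equals $B(\phi,\cdot)$ for some $\phi\in\mathcal X$.
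\item[(c)] (Stability of the index, \cite[Chapter IV, \S5]{Ka}.) Let $T_\Lambda:\mathcal X\to\mathcal Y$ be a norm continuous family of bounded operators on an interval, with $\|\phi\|\lesssim\|T_\Lambda\phi\|+\|\mathcal K\phi\|$. Then each $T_\Lambda$ has closed range and finite dimensional kernel, and its index does not depend on $\Lambda$.
\end{itemize}
\end{lemm}

\end{document}
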